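\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Cu}{\mathrm{Cu}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[Comparison in minimal tensor products]
{Strict comparison and pure infiniteness do not pass to minimal tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two simple, separable, unital C*-algebras are constructed such that the first one is pure, has real rank 0, stable rank 1, and a unique trace, while their minimal tensor product has infinite radius of comparison. It is also shown that every separable unital C*-algebra is a corner of a quotient of the minimal tensor product of two purely infinite C*-algebras. Thus, the tensor product problem has a negative answer both for pure and for purely infinite C*-algebras.
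\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the question of whether regularity of the Cuntz semigroup of a C*-algebra $A$ is inherited by the minimal tensor products $A\otimes B$. The question has two standard forms. The older one goes back to Kirchberg and R\o rdam \cite[Section 5]{KR}: if $A$ is purely infinite, is $A\otimes B$ purely infinite? The other concerns Winter's pure C*-algebras \cite{Win,APTV}, that is, those with an almost unperforated and almost divisible Cuntz semigroup: if $A$ is pure, is $A\otimes B$ pure? For a simple algebra, almost unperforation amounts to strict comparison of positive elements.

Several positive results are known. It is shown in \cite{OA1} that a separable, simple, non-elementary, nuclear C*-algebra with strict comparison absorbs the Jiang--Su algebra. All tensor products with such an algebra are therefore pure \cite{Ror04,Win}. Without assuming that $A$ is nuclear, Seth and Vilalta prove in \cite{SV} that $A\otimes B$ is pure if $A$ is simple and pure and $B$ is a unital, separable, approximately subhomogeneous algebra. Ozawa obtains in \cite{Oz} permanence results for the stronger property of selflessness, under exactness hypotheses. On the infinite side, it is shown in \cite{OA2} that purely infinite C*-algebras are strongly purely infinite. Together with a theorem of Kirchberg and Sierakowski \cite{KS}, this answers Kirchberg and R\o rdam's question affirmatively whenever $B$ is exact.

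We show that in general both questions have a negative answer. For pureness this happens already among simple algebras.

\begin{theorem}\label{1}
There exist separable, simple, unital, stably finite C*-algebras $A$ and $B$ with the following properties.

(i) $A$ is pure, and has real rank 0, stable rank 1, and a unique tracial state.

(ii) For every integer $r\geq 1$ there is a projection $p\in M_{9r}(A\otimes B)$ such that
\[
9r^2[p]\leq 9r[1]\ \hbox{ in }\Cu(A\otimes B)
\qquad\hbox{and}\qquad
r[1]-[p]\notin K_0(A\otimes B)^+.
\]
In particular, $A\otimes B$ does not have strict comparison, is not pure, and has infinite radius of comparison.
\end{theorem}

Thus, $p$ has size at most $1/r$ for every normalized quasitrace, but does not fit under $r$ copies of the unit. The smallness of $p$ is certified by an inequality in the Cuntz semigroup, so the failure of comparison is not due to a discrepancy between traces and quasitraces.

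The tensor product of a simple purely infinite C*-algebra with a simple C*-algebra is purely infinite, by Kirchberg's slice lemma (see \cite[Section 4.1]{Ror02}). The next theorem shows that a single ideal in the second factor is enough to destroy this conclusion, even if that factor is purely infinite too.

\begin{theorem}\label{2}
There is a separable, simple, unital, purely infinite C*-algebra $A$ with the following property. For every separable unital C*-algebra $G\neq 0$ there is a separable, unital, purely infinite C*-algebra $B$, with exactly one non-trivial closed ideal $J$, such that $G$ is isomorphic to a corner of $(A\otimes B)/(A\otimes J)$.

For $G=\C$ the algebra $A\otimes B$ is neither purely infinite nor pure, although $A$ and $B$ have both properties.
\end{theorem}

Our construction resembles one of Robert and Santiago \cite[Sections 4.3 and 5]{RS}. They exhibit a positive element over $S^2$ with a twisted eigenprojection that the Cuntz semigroup does not detect, because the corresponding eigenvalue is isolated at each point but not uniformly. They recover this projection by tensoring with an auxiliary element that opens a spectral gap. They also carry its Chern class into a simple algebra by Villadsen's method \cite{Vil}. We follow them in this last step, but work with a non-commutative auxiliary factor, and take the spectral gap from property (T). This produces a projection of rank 1 in $M_d\otimes C(X,M_d)$, uniformly in $d$, whose line bundle embeds only in trivial bundles of rank at least of the order of $d^2$. Since $d^2$ is also the rank of the unit, the obstruction survives the point evaluations needed to make both factors simple.

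The projection given by property (T) is the one used by Wassermann in \cite{Was} to obtain non-exact C*-algebras. Our inductive limits are variations on those of Goodearl \cite{Goo}, Dadarlat \cite{Dad}, and Brown \cite{Bro}, and the algebras of Theorem \ref{2} are built from Kumjian's \cite{Kum}. Non-exactness was used by Kodaka and Osaka \cite{KO}, and by Pasnicu and R\o rdam \cite{PR}, to show that real rank 0 and the ideal property do not pass to minimal tensor products. These are the closest negative results known to us.

\section{Preliminary definitions and results}
We fix notation here, recall the facts that will be quoted later, and introduce the projection on which both proofs rest.

\subsection{Comparison of positive elements.}
For $a,b\in (A\otimes\mathcal K)^+$ write $a\precsim b$ if $x_n^*bx_n\to a$ for some sequence $(x_n)$. The classes of the associated equivalence relation form the Cuntz semigroup $\Cu(A)$. We refer to \cite{CEI} for its basic properties and for the compact containment relation $\ll$. On projections, $\precsim$ is Murray--von Neumann subequivalence. A projection \emph{over} $A$ is a projection in some $M_s(A)$.

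The semigroup $\Cu(A)$ is \emph{almost unperforated} if $(k+1)x\leq ky$ implies $x\leq y$. It is \emph{almost divisible} if for $x'\ll x$ and $k\geq 1$ there is $y$ with $ky\leq x$ and $x'\leq (k+1)y$. The algebra $A$ is \emph{pure} if both conditions hold. Each of them passes to quotients and to hereditary subalgebras, by the description of the Cuntz semigroups of ideals and quotients in \cite{CRS}. If $A$ has real rank 0, every element of $\Cu(A)$ is the supremum of an increasing sequence of classes of projections, and these classes are compact. In that case it suffices to check both conditions on projections over $A$.

The \emph{radius of comparison} of a unital stably finite algebra is the infimum of the numbers $s>0$ such that $a\precsim b$ whenever $d_\tau(a)+s<d_\tau(b)$ for all normalized 2-quasitraces $\tau$. Here $d_\tau(a)=\lim_n\tau(a^{1/n})$. \emph{Strict comparison} is this condition with $s=0$.

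A C*-algebra $A$ is \emph{purely infinite} if $2x=x$ for all $x\in \Cu(A)$. Such an algebra is clearly pure. By \cite[Section 4]{KR}, this definition agrees with the usual one, and pure infiniteness passes to quotients, hereditary subalgebras, stabilizations, and extensions.

\subsection{Tensor products.}
All tensor products of C*-algebras are minimal. We use three standard facts. Tensor products of injective homomorphisms are injective. Completely positive contractions may be tensored. If $(\rho_i)$ and $(\sigma_j)$ are separating families of representations of $A$ and $B$, then $(\rho_i\otimes\sigma_j)$ is a separating family for $A\otimes B$. The last fact allows us to compute spectra and to verify inequalities coordinatewise when $A$ and $B$ are subalgebras of products.

We identify $\C^d\otimes\C^{d'}$ with the space $M_{d\times d'}$ of matrices, with the norm $\|\eta\|_2=\Tr(\eta^*\eta)^{1/2}$. Then
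\[
(a\otimes b)\eta=a\eta b^{T},
\]
where $b^T$ is the transpose of $b$. The normalized trace is denoted by $\tr$, and the $n$-th coordinate map of a product by $\ev_n$.

\subsection{The Kazhdan projection.}
Let $\Gamma=\mathrm{SL}_3(\Z)$. For each prime $q$, this group acts doubly transitively on the projective plane over $\mathbb F_q$. Its representation on the functions of sum zero is therefore irreducible. This representation has the even dimension $q^2+q$ and can be written with real orthogonal matrices. In this way we get irreducible representations $\pi_n\colon \Gamma\to M_{d_n}$, with $d_1<d_2<\cdots$ even. Passing to a subsequence, we assume that $\tr\pi_n(g)$ converges for every $g\in\Gamma$. Set
\[
u_g=(\pi_n(g))_n,\qquad D=C^*(u_g\mid g\in\Gamma)\subseteq \prod_n M_{d_n}.
\]
The algebra $D$ is closed under transposition, and $\tr(a_n)$ converges for every $a\in D$. All of this, and the next lemma, remain valid for any subsequence of $(\pi_n)$.

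Let $P_n\in M_{d_n}\otimes M_{d_n}$ be the projection of rank 1 onto the span of the identity matrix.

\begin{lemma}[cf.\ \cite{Was}]\label{kazhdan}
There is a projection $P\in D\otimes D$ such that $(\ev_m\otimes\ev_n)(P)$ equals $P_n$ if $m=n$, and $0$ otherwise. Moreover, $D$ contains $\bigoplus_n M_{d_n}$.
\end{lemma}
\begin{proof}
Let $F$ be a finite symmetric generating set of $\Gamma$. The group $\Gamma$ has property (T) (see \cite{BHV}). Hence there is $\kappa>0$ such that, in every unitary representation, $|F|^{-1}\sum_{g\in F}g$ has spectrum in $[-1,1-\kappa]\cup\{1\}$. Its eigenspace for the eigenvalue 1 is the space of invariant vectors. Let $P\in D\otimes D$ be the spectral projection of $|F|^{-1}\sum_{g\in F}u_g\otimes u_g$ at 1. The invariant vectors of $\pi_m\otimes\pi_n$ are the intertwiners from $\pi_n$ to $\pi_m$, so the first assertion follows from Schur's lemma.

Let $q_n$ be the unit of the $n$-th factor of the product. Then $((\tr\circ\ev_n)\otimes\id)(P)=d_n^{-2}q_n$. Thus $q_n\in D$, and $q_nD=M_{d_n}$ by irreducibility.
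\end{proof}

We keep the notation $q_n$, and regard $P_n=(q_n\otimes 1)P$ as an element of $D\otimes D$.

\section{Proofs of Theorems 1 and 2}

\subsection{Two inductive limits.}
The two propositions of this subsection provide the factors in Theorem \ref{1}. In both of them the essential point is that, at each finite stage, the size of the $n$-th coordinate has at most doubled for all large $n$.

\begin{proposition}\label{first}
Let $C$ be a separable C*-algebra with $D\subseteq C\subseteq\prod_nM_{d_n}$. There exist integers $n_0<n_1<\cdots$ and an inductive sequence $A_0\to A_1\to\cdots$ of separable C*-algebras, with unital injective connecting maps, such that the following hold.

(i) $A_0$ is a subalgebra of $\prod_j M_{d_{n_j}}$ that contains the restriction of $C$ to these coordinates.

(ii) If $l\geq j$ and $n=n_l$, then $A_j$ has a unital representation of dimension at most $2d_n$ whose restriction to $A_0$ is the direct sum of $\ev_n$ and of copies of $\ev_{n_0},\dots,\ev_{n_{j-1}}$.

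(iii) $A=\varinjlim A_j$ is simple and pure, and has real rank 0, stable rank 1, and a unique tracial state.
\end{proposition}
\begin{proof}
Let $I\subseteq\N$ be infinite and let $k_n\leq 2d_n$ for $n\in I$. Call a separable unital subalgebra $E$ of $\prod_{n\in I}M_{k_n}$ \emph{admissible} if

(a) $E$ has real rank 0 and stable rank 1,

(b) any two projections $e$ and $f$ over $E$ have subprojections $e'$ and $f'$, equivalent over $E$, with $\rank e'_n=\min(\rank e_n,\rank f_n)$ for all $n\in I$,

(c) $\lim_{n\in I}\Tr(c_n)/d_n$ exists for every $c\in E$.

\noindent
The restriction of an admissible algebra to an infinite subset of $I$ is admissible. Indeed, (a) passes to quotients, and projections over a quotient of an algebra of real rank 0 lift \cite{BP}.

Any separable subalgebra can be made admissible by first enlarging it and then restricting it to an infinite subset of $I$. To see this, note that the whole product satisfies (a) and (b). Adjoin to the given subalgebra invertible approximants of a dense sequence of its elements, and selfadjoint invertible approximants of a dense sequence of its selfadjoint elements. Also adjoin the entries of partial isometries as in (b), for each of the countably many pairs of equivalence classes of projections. Repeat this countably many times and take the closure of the union. The resulting algebra satisfies (a) and (b). A diagonal argument then gives a subset of $I$ on which (c) holds.

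We now define infinite sets $I_0\supseteq I_1\supseteq\cdots$ and admissible algebras $C_j\subseteq\prod_{n\in I_j}M_{d_{j,n}}$. Set $d_{0,n}=d_n$, and obtain $I_0$ and $C_0$ from $C$ as just described. Given $C_j$, set
\[
n_j=\min I_j,\quad s_j=d_{j,n_j},\quad m_{j,n}=\lfloor 2^{-j-1}d_n/s_j\rfloor,\quad d_{j+1,n}=d_{j,n}+m_{j,n}s_j.
\]
Then $d_{j+1,n}\leq d_n+\sum_{i\leq j}2^{-i-1}d_n\leq 2d_n$. For those $n\in I_j\setminus\{n_j\}$ with $m_{j,n}\geq 1$, define
\begin{equation}\label{connect}
\phi_j(c)_n=c_n\oplus c_{n_j}^{\oplus m_{j,n}},\qquad c\in C_j.
\end{equation}
Obtain $I_{j+1}$ and $C_{j+1}$ by enlarging and restricting $\phi_j(C_j)$.

Let $A_j$ be the restriction of $C_j$ to $\{n_j,n_{j+1},\dots\}$. It is admissible, and \eqref{connect} defines a unital injective homomorphism $A_j\to A_{j+1}$. Statement (i) holds by construction, and the coordinate maps of $A_j$ give (ii). The limit $A$ has real rank 0 and stable rank 1.

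Let us determine the order on projections. Let $e\in M_s(A_i)$ be a projection. For $j\geq i$ and $n\in\{n_j,n_{j+1},\dots\}$, let $t_{j,n}(e)$ be the rank of the $n$-th coordinate of the image of $e$ in $M_s(A_j)$, divided by $d_n$. By \eqref{connect},
\begin{equation}\label{increments}
0\leq t_{j+1,n}(e)-t_{j,n}(e)\leq 2^{-j-1}s.
\end{equation}
By (c), the limit $t_j(e)=\lim_n t_{j,n}(e)$ exists. By \eqref{increments}, these numbers increase with $j$ to a finite limit $t(e)$. This defines an additive function $t$ on the equivalence classes of projections over $A$. If $e\neq 0$, then $e_{n_j}\neq 0$ for some $j\geq i$, and so $t(e)\geq t_{j+1}(e)\geq 2^{-j-1}/s_j>0$. We claim that
\begin{equation}\label{compare}
t(e)<t(f)\ \Longrightarrow\ e\precsim f.
\end{equation}
We may assume that $e,f\in M_s(A_i)$. Choose $j\geq i$ with $t_j(e)+2^{-j}s<t_j(f)$. Then choose $l\geq j$ such that $t_{j,n}(e)+2^{-j}s<t_{j,n}(f)$ for all $n\in\{n_l,n_{l+1},\dots\}$. By \eqref{increments}, $t_{l,n}(e)<t_{l,n}(f)$ at every coordinate $n$ of $A_l$. Hence $e\precsim f$ over $A_l$, by (b).

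By \eqref{compare} every non-zero projection of $A$ is full. Since $A$ has real rank 0, it is simple. It has a tracial state, because each $A_j$ has one. Applying \eqref{compare} to multiples of $e$ and of $1$, we see that every tracial state takes the value $t(e)/t(1)$ at $e$. The projections span a dense subspace of $A$, so the tracial state is unique.

If $(k+1)[e]\leq k[f]$ and $e\neq 0$, then $t(e)<t(f)$, and so $e\precsim f$. This gives almost unperforation. Since $A_0$ contains infinitely many non-zero orthogonal projections, $t$ takes arbitrarily small positive values. Its range is therefore dense in $[0,\infty)$. Given $e\neq 0$ and $k\geq 1$, we can thus find $f$ with $t(e)/(k+1)<t(f)<t(e)/k$. Then $k[f]\leq[e]\leq(k+1)[f]$. Hence $A$ is pure.
\end{proof}

\begin{proposition}\label{second}
Let $X_1,X_2,\dots$ be non-empty compact metric spaces, and let $S_0=\prod_nC(X_n,M_{d_n})$. There is an inductive sequence $S_0\to S_1\to\cdots$, with unital injective connecting maps, such that the following hold.

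(i) For each $j$ and all sufficiently large $n$, there is a unital homomorphism $S_j\to C(X_n,M_{d'})$ with $d'\leq 2d_n$. Its restriction to $S_0$ is the direct sum of $\ev_n$ and of finitely many point evaluations of $S_0$, the latter regarded as constant functions on $X_n$.

(ii) $S=\varinjlim S_j$ is simple and has a tracial state.
\end{proposition}
\begin{proof}
Choose a sequence $(z_j)_{j\geq 0}$ in $\bigsqcup_nX_n$ all of whose tails are dense. We define $S_j=\prod_nC(X_n,M_{d'_{j,n}})$ recursively, starting from $d'_{0,n}=d_n$. Let $\rho_j\colon S_j\to M_{s_j}$ be the evaluation at $z_j$. Set
\[
m_{j,n}=\lceil 2^{-j-2}d_n/s_j\rceil,\qquad d'_{j+1,n}=d'_{j,n}+m_{j,n}s_j,
\]
and define $\psi_j\colon S_j\to S_{j+1}$ by $\psi_j(b)_n=b_n\oplus\rho_j(b)^{\oplus m_{j,n}}$. Then
\begin{equation}\label{sizes}
d'_{j,n}\leq \tfrac32 d_n+s_0+\dots+s_{j-1}.
\end{equation}
As $d_n\to\infty$, the coordinate maps of $S_j$ give (i).

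Let $b\in S_i$ be positive and non-zero. There is $j\geq i$ such that $b$ does not vanish at $z_j$. The image of $b$ in $S_{j+1}$ then dominates a positive multiple of a projection $f$ whose $n$-th coordinate is constant, of rank $m_{j,n}$. By \eqref{sizes} there is an integer $k$ with $d'_{j+1,n}\leq km_{j,n}$ for all $n$. Hence $[1]\leq k[f]$, and $b$ is full in $S_{j+1}$. Every non-zero closed ideal of $S$ meets some $S_i$ non-trivially, so $S$ is simple. It has a tracial state because each $S_j$ has one.
\end{proof}

\subsection{Matrices of large rank.}
The next lemma gives a projective space, of dimension proportional to $d^2$, that parametrizes vectors of $\C^d\otimes\C^{Kd}$ with evenly spread singular values.

\begin{lemma}\label{family}
Let $d$ be even and $K\geq 1$. There is a subspace $V\subseteq M_{d\times Kd}$ of dimension $(2K-1)d^2/4$, and a continuous map $\eta$ from the unit sphere of $V$ to $M_{d\times Kd}$, such that
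\[
\eta(\lambda v)=\lambda\eta(v)\ \hbox{ for }|\lambda|=1,\qquad \|\eta(v)\|\leq 1,\qquad d/2\leq\|\eta(v)\|_2^2\leq d.
\]
\end{lemma}
\begin{proof}
The matrices of rank at most $d/2$ form an algebraic cone in $M_{d\times Kd}$ of codimension $(d-d/2)(Kd-d/2)=(2K-1)d^2/4$ (see \cite[Proposition 12.2]{Har}). A generic linear subspace $V$ of that dimension meets this cone only at 0. Let $\theta>0$ be the minimum, on the unit sphere of $V$, of the $(d/2)$-th largest singular value. Set $\eta(v)=v\cdot\max(\theta,|v|)^{-1}$, using the functional calculus of $|v|=(v^*v)^{1/2}$. The $d$ singular values of $\eta(v)$ are at most 1, and at least $d/2$ of them equal 1.
\end{proof}

For $k\geq 1$ let $\zeta=e^{2\pi i/(8k)}$ and $w_{k,d}=\mathrm{diag}(\zeta,\zeta^2,\dots,\zeta^d)\in M_d$.

\begin{lemma}\label{independent}
For every $k$ there is $\delta>0$ with the following property. If $d\geq 8k$, and $\eta$ is a matrix with $d$ rows such that $\|\eta\|\leq 1$ and $\|\eta\|_2^2\geq d/2$, then
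\[
\Big\|\sum_{i=0}^{k-1}\lambda_iw_{k,d}^i\,\eta\Big\|_2^2\geq \delta\,\|\eta\|_2^2\sum_{i=0}^{k-1}|\lambda_i|^2\qquad\hbox{for all }\lambda\in\C^k.
\]
\end{lemma}
\begin{proof}
For a unit vector $\lambda$, the polynomial $f(x)=\sum_i\lambda_ix^i$ has at most $k-1$ zeros. So the $k$-th smallest of the numbers $|f(\zeta^j)|$, $1\leq j\leq 8k$, is positive. It depends continuously on $\lambda$, and hence is bounded below by some $\gamma>0$ that depends only on $k$.

Let $e$ be the spectral projection of $w_{k,d}$ for the set where $|f|<\gamma$. Each eigenvalue of $w_{k,d}$ has multiplicity at most $\lceil d/(8k)\rceil\leq d/(4k)$, so $\rank e\leq d/4$. Thus $\|e\eta\|_2^2\leq d/4\leq\|\eta\|_2^2/2$, and
\[
\|f(w_{k,d})\eta\|_2^2\geq\gamma^2\|(1-e)\eta\|_2^2\geq\tfrac12\gamma^2\|\eta\|_2^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{1}}
\begin{proof}[Proof of Theorem \ref{1}]
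Apply Proposition \ref{first} to the C*-algebra generated by $D$ and the unitaries $w_k=(w_{k,d_n})_n$, $k\geq 1$. This gives an algebra $A=\varinjlim A_j$ satisfying (i). Let us replace $(\pi_n)$ by the subsequence given by that proposition, and renumber it. Then $D\subseteq A_0\subseteq\prod_nM_{d_n}$, and $w_k\in A_0$ for all $k$.

Choose pairwise disjoint infinite sets $N_r\subseteq\N$, $r\geq 1$, such that $d_n\geq 72r^2$ for $n\in N_r$. For $n\in N_r$, let $V_n$ and $\eta_n$ be given by Lemma \ref{family} with $d=d_n$ and $K=9r$. Let $X_n$ be the projective space of $V_n$. Notice that
\begin{equation}\label{dimension}
\dim V_n=(18r-1)d_n^2/4>4rd_n^2.
\end{equation}
For the remaining $n$ let $X_n$ be a point. Let $S=\varinjlim S_j$ be given by Proposition \ref{second}. We first prove (ii) with $S$ in place of $B$. Fix $r$, and set $K=9r$ and $k=9r^2$.

\emph{Construction of $p$.} Identify $M_K(S_0)$ with $\prod_nC(X_n,M_{Kd_n})$. Define a completely positive contraction $\Psi\colon D\to M_K(S_0)$ by
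\[
\Psi(b)_n([v])=\eta_n(v)^T\,b_n\,\big(\eta_n(v)^T\big)^*\qquad (n\in N_r,\ v\in V_n,\ \|v\|_2=1),
\]
and $\Psi(b)_n=0$ for $n\notin N_r$. The right side does not change when $v$ is multiplied by a scalar of modulus 1, so it defines a continuous function on $X_n$. Let
\[
x=(\id\otimes\Psi)(P)\in A_0\otimes M_K(S_0).
\]
Consider the value of $x$ at the coordinate $m$ of $A_0$ and the point $[v]\in X_n$. By Lemma \ref{kazhdan}, it is 0 unless $m=n\in N_r$. In that case it is
\[
(1\otimes\eta_n(v)^T)\,P_n\,(1\otimes\eta_n(v)^T)^*.
\]
The operator $1\otimes\eta_n(v)^T$ sends the identity matrix to $\eta_n(v)$. Hence this value is $\|\eta_n(v)\|_2^2/d_n$ times the projection onto $\C\eta_n(v)$. It follows that the spectrum of $x$ is contained in $\{0\}\cup[\frac12,1]$.

Let $p\in M_K(A_0\otimes S_0)$ be the support projection of $x$. Its $(m,n)$ coordinate is 0 unless $m=n\in N_r$, and in that case it is the projection onto the line bundle $L_n$ over $X_n$ with fibres $\C\eta_n(v)$. The map $\lambda v\mapsto\lambda\eta_n(v)$ is an isomorphism from the tautological line bundle of $X_n$ onto $L_n$.

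\emph{The inequality $k[p]\leq K[1]$.} Consider the row
\[
y=\big(p,\ (w_k\otimes1)p,\ \dots,\ (w_k^{k-1}\otimes 1)p\big),
\]
with entries in $A_0\otimes M_K(S_0)$. We have $y=yp^{\oplus k}$. Since $d_n\geq 8k$ for $n\in N_r$, Lemma \ref{independent} shows that $y^*y\geq\delta p^{\oplus k}$ at every coordinate and every point. So this inequality holds in the algebra, and $y^*y$ is invertible in the corner of $p^{\oplus k}$. Then $y(y^*y)^{-1/2}$ is a partial isometry from $p^{\oplus k}$ to a projection in $M_K(A_0\otimes S_0)$. Thus $k[p]\leq K[1]$.

\emph{The class $r[1]-[p]$ is not positive.} Suppose that it is positive in $K_0(A\otimes S)$. The connecting maps are injective, so $A\otimes S$ is the closure of the increasing union of the algebras $A_j\otimes S_j$. Hence there are $j$ and a projection $q$ over $A_j\otimes S_j$ such that
\begin{equation}\label{positive}
r[1]-[p]=[q]\quad\hbox{in }K_0(A_j\otimes S_j).
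\end{equation}
Choose $n\in N_r$ so large that Proposition \ref{first} (ii) and Proposition \ref{second} (i) both apply to $j$ and $n$. The tensor product of the two homomorphisms given there is a unital homomorphism
\[
\Phi\colon A_j\otimes S_j\to C(X_n,M_{s}),\qquad s\leq 4d_n^2.
\]
The projection $\Phi(p)$ is a direct sum of blocks of three kinds. The block given by $\ev_n\otimes\ev_n$ occurs once, and corresponds to $L_n$. The blocks given by $\ev_m\otimes\ev_n$, with $m\neq n$, are 0. The blocks involving a point evaluation of $S_0$ are constant on $X_n$. Thus, $\Phi(p)$ corresponds to the sum of $L_n$ and a trivial bundle.

Let $Q$ be the vector bundle of $\Phi(q)$. By \eqref{positive}, $\rank Q<rs\leq 4rd_n^2$, and the total Chern class of $Q$ is $(1+h)^{-1}$, where $h=c_1(L_n)$. Setting $\nu=\dim V_n$, we have $H^*(X_n;\Z)=\Z[h]/(h^\nu)$. Therefore $c_{\nu-1}(Q)=(-h)^{\nu-1}\neq 0$. By \eqref{dimension}, this gives $\rank Q\geq \nu-1\geq 4rd_n^2$, a contradiction.

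\emph{Passage to a separable algebra.} As $r$ varies we have obtained countably many elements $p$ and $y$. Their entries lie in $A\otimes B_0$ for some separable unital subalgebra $B_0$ of $S$. Every separable subalgebra of a simple C*-algebra is contained in a simple separable one (see \cite[II.8.5]{Bla}). Choose such an algebra $B$ with $B_0\subseteq B\subseteq S$. The inequalities $9r^2[p]\leq 9r[1]$ hold over $A\otimes B$. The classes $r[1]-[p]$ are not positive in $K_0(A\otimes B)$, since their images in $K_0(A\otimes S)$ are not. This proves (ii). The algebras $A$, $B$, and $A\otimes B$ are simple and have tracial states, so they are stably finite.

Finally, by (ii), $d_\tau(p)\leq 1/r$ for every normalized 2-quasitrace $\tau$ on $A\otimes B$, while $[p]\not\leq r[1]$. So strict comparison fails, and the radius of comparison is at least $r-1/r$ for every $r$. For $r=2$ we have $19[p]\leq 18[1]$ and $[p]\not\leq[1]$, so $\Cu(A\otimes B)$ is not almost unperforated.
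\end{proof}

\subsection{Proof of Theorem \ref{2}}
Let $C$ be a separable unital C*-algebra. Let $\sigma$ be a faithful unital representation of $C$ on a separable Hilbert space $H$, whose range contains no non-zero compact operator. Denote by $\mathcal O(C,\sigma)$ the universal unital C*-algebra generated by a unital copy of $C$ and by elements $T_\xi$, depending linearly on $\xi\in H$, such that
\begin{equation}\label{toeplitz}
T_\xi^*T_{\xi'}=\langle\xi,\xi'\rangle 1,\qquad cT_\xi=T_{\sigma(c)\xi}\quad(c\in C).
\end{equation}
(Inner products are linear in the second variable.) This is the Toeplitz--Pimsner algebra of the bimodule $H\otimes C$, which here coincides with its Cuntz--Pimsner algebra. Kumjian shows in \cite{Kum} that $\mathcal O(C,\sigma)$ is simple and purely infinite. No nuclearity is required for this result.

\begin{proof}[Proof of Theorem \ref{2}]
Represent $D$ on $H_0=\bigoplus_n\C^{d_n}$, and let $\sigma_0$ be the countably infinite multiple of this representation. Set $A=\mathcal O(D,\sigma_0)$. We write $R_\xi$ for its generators $T_\xi$.

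\emph{Construction of $B$.} Embed $G$ unitally in a separable, simple, purely infinite C*-algebra $E$, using Kumjian's theorem. Let
\[
C=D\otimes G,\qquad I=\Big(\bigoplus_nM_{d_n}\Big)\otimes G.
\]
Then $I$ is a proper ideal of $C$. Let $\sigma$ be the countably infinite multiple of a faithful unital representation of $C/I$ on a separable space, and let $H$ be the Hilbert space of $\sigma$. We also regard $\sigma$ as a representation of $C$. Let $\mathcal F=\bigoplus_{k\geq 0}H^{\otimes k}\otimes H_0$, so that $\mathcal F=H_0\oplus(H\otimes\mathcal F)$.

We work in $\mathcal B(\mathcal F)\otimes E$. Embed $C$ unitally in this algebra as follows. On the summand $H_0$ use the inclusion $D\otimes G\subseteq\mathcal B(H_0)\otimes E$, and on the summand $H\otimes \mathcal F$ use $c\mapsto\sigma(c)\otimes 1_{\mathcal F}\otimes 1_E$. For $\xi\in H$, let $T_\xi$ be the creation operator $f\mapsto\xi\otimes f$ on $\mathcal F$, tensored with $1_E$. The relations \eqref{toeplitz} hold. Set
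\[
J=\mathcal K(\mathcal F)\otimes E,\qquad B=C^*(C,\,T_\xi\mid\xi\in H)+J.
\]
The ideal $J$ is simple, purely infinite, and essential in $B$. It contains $I$, because $\sigma(I)=0$ and $I\subseteq\mathcal K(H_0)\otimes E$. Hence $B/J$ is a non-zero quotient of $\mathcal O(C/I,\sigma)$, and so it is simple and purely infinite. It follows that $B$ is purely infinite, and that $J$ is its only non-trivial closed ideal.

We have $D\otimes D\otimes G=D\otimes C\subseteq A\otimes B$. Let $\widetilde P=P\otimes 1_G$, and let $e$ be its image in $(A\otimes B)/(A\otimes J)$. Let us show that the homomorphism
\[
\iota\colon G\to e\,\frac{A\otimes B}{A\otimes J}\,e,\qquad \iota(g)=P\otimes g+A\otimes J,
\]
is an isomorphism.

\emph{Injectivity.} By Arveson's theorem, the inclusion $D\subseteq\mathcal B(H_0)$ extends to a unital completely positive map $\alpha\colon A\to\mathcal B(H_0)$. Let $\beta\colon B\to\mathcal B(H_0)\otimes E$ be the compression to the summand $H_0$. Let $\omega_n$ be the state on $\mathcal B(H_0)\otimes\mathcal B(H_0)$ given by a unit vector in the range of $P_n$. Consider the contractions
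\[
\Theta_n=(\omega_n\otimes\id_E)\circ(\alpha\otimes\beta)\colon A\otimes B\to E.
\]
We have $\Theta_n(P\otimes g)=g$ for all $n$. On the other hand, if $a\in A$ and $b\in J$, then $\beta(b)\in\mathcal K(H_0)\otimes E$, and so
\[
\|\Theta_n(a\otimes b)\|\leq\|a\|\,\|(q_n\otimes 1)\beta(b)(q_n\otimes 1)\|\to 0.
\]
Thus $\Theta_n\to 0$ pointwise on $A\otimes J$. Hence $P\otimes g\in A\otimes J$ only if $g=0$.

\emph{Surjectivity.} By \eqref{toeplitz}, $A$ is the closed linear span of $D$ and of the sets $R_\xi A$ and $AR_\xi^*$. Likewise, $B$ is the closed linear span of $C$, of $J$, and of the sets $T_\xi B$ and $BT_\xi^*$. Notice that $P_n\otimes g\in D\otimes I\subseteq A\otimes J$ for all $n$ and $g$.

Suppose that $\xi$ is in the range of $\sigma_0(q_1+\dots+q_n)$. Then $R_\xi=(q_1+\dots+q_n)R_\xi$, whence
\[
\widetilde P(R_\xi\otimes 1)=\big((P_1+\dots+P_n)\otimes 1_G\big)(R_\xi\otimes 1)\in A\otimes J.
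\]
Such vectors are dense, so $\widetilde P(R_\xi\otimes 1)\in A\otimes J$ for every $\xi$.

Next let $\xi\in H$, and let $\omega(c)=\langle\xi,\sigma(c)\xi\rangle$ for $c\in C$. By \eqref{toeplitz},
\[
(1\otimes T_\xi)^*\widetilde P(1\otimes T_\xi)=(\id\otimes\omega)(\widetilde P)\otimes 1.
\]
The $n$-th coordinate of $(\id\otimes\omega)(\widetilde P)\in D$ is $(\id\otimes\omega)(P_n\otimes 1_G)$. This is 0, because $\omega$ vanishes on $I$. Thus $\widetilde P(1\otimes T_\xi)=0$.

These two computations and their adjoints show that the corner of $e$ is the closed linear span of the images of the elements $P(a\otimes b)P\otimes g$, with $a,b\in D$ and $g\in G$. The $(n,n)$ coordinate of $P(a\otimes b)P$ is $\tr(a_nb_n^T)P_n$, and its other coordinates are 0. Since $ab^T\in D$, the numbers $\tr(a_nb_n^T)$ converge to some $\lambda\in\C$. Therefore
\[
P(a\otimes b)P\otimes g-\lambda P\otimes g=\sum_n\big(\tr(a_nb_n^T)-\lambda\big)P_n\otimes g\in A\otimes J,
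\]
the series being norm convergent. So $\iota$ has dense range, and is onto.

If $G=\C$, then $\C$ is a hereditary subalgebra of a quotient of $A\otimes B$. Since $\Cu(\C)$ is not almost divisible, $A\otimes B$ is not pure. In particular, it is not purely infinite.
\end{proof}

\section{Examples and questions}

\subsection{Further examples.}

\begin{example}
Let $A$ be the simple purely infinite algebra of Theorem \ref{2}, and let $C^*(F_2)$ be the full C*-algebra of the free group on two generators. Then $A\otimes C^*(F_2)$ is neither purely infinite nor pure. Indeed, $\mathrm{SL}_3(\Z)$ is generated by two elements, so $A\otimes C^*(F_2)$ maps onto $A\otimes D$. Take $G=\C$ in the previous proof. The image of $A\otimes D$ in $(A\otimes B)/(A\otimes J)$ contains the projection $e$, whose corner is $\C$.
\end{example}

\begin{example}
The tensor product of two purely infinite algebras may fail to be almost unperforated, as well as almost divisible. Take $G=C(\mathbb{CP}^2)$ in Theorem \ref{2}, and let $L$ be the tautological line bundle. The Chern class argument in the proof of Theorem \ref{1} shows that $L$ does not embed in the trivial bundle of rank 2. On the other hand, for dimension reasons $L^{\oplus(k+1)}$ embeds in the trivial bundle of rank $2k$ when $k$ is large. So $\Cu(G)$ is not almost unperforated, and hence neither is $\Cu(A\otimes B)$.
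\end{example}

\subsection{The remaining cases.}
In Theorem \ref{1} both factors are simple, but only one of them is shown to be pure. In Theorem \ref{2} both are pure, but one of them is not simple. Moreover, both constructions use the non-exact algebra $D$. Our results therefore do not decide the following.

\emph{Question.} Is $A\otimes B$ pure if $A$ and $B$ are both simple and pure? Is it pure if $A$ is pure and $B$ is exact?

\begin{thebibliography}{99}

\bibitem{APTV} R. Antoine, F. Perera, H. Thiel, and E. Vilalta, \emph{Pure C*-algebras}, arXiv:2406.11052.

\bibitem{BHV} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{Bla} B. Blackadar, \emph{Operator algebras}, Encyclopaedia Math. Sci. 122, Springer, 2006.

\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{C*-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991).

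\bibitem{Bro} N. P. Brown, \emph{Invariant means and finite representation theory of C*-algebras}, Mem. Amer. Math. Soc. \textbf{184} (2006).

\bibitem{CRS} A. Ciuperca, L. Robert, and L. Santiago, \emph{The Cuntz semigroup of ideals and quotients and a generalized Kasparov stabilization theorem}, J. Operator Theory \textbf{64} (2010).

\bibitem{CEI} K. T. Coward, G. A. Elliott, and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C*-algebras}, J. Reine Angew. Math. \textbf{623} (2008).

\bibitem{Dad} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122} (2000).

\bibitem{Goo} K. R. Goodearl, \emph{Notes on a class of simple C*-algebras with real rank zero}, Publ. Mat. \textbf{36} (1992).

\bibitem{Har} J. Harris, \emph{Algebraic geometry: a first course}, Grad. Texts in Math. 133, Springer, 1992.

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Non-simple purely infinite C*-algebras}, Amer. J. Math. \textbf{122} (2000).

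\bibitem{KS} E. Kirchberg and A. Sierakowski, \emph{Filling families and strong pure infiniteness}, preprint, 2015.

\bibitem{KO} K. Kodaka and H. Osaka, \emph{Real rank of tensor products of C*-algebras}, Proc. Amer. Math. Soc. \textbf{123} (1995).

\bibitem{Kum} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. \textbf{217} (2004).

\bibitem{OA1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Weak pure infiniteness and $\mathcal O_\infty$ absorption}, preprint, September 2026, github.com/openai/math.

\bibitem{Oz} N. Ozawa, \emph{Proximality and selflessness for group C*-algebras}, preprint, 2025.

\bibitem{PR} C. Pasnicu and M. R\o rdam, \emph{Tensor products of C*-algebras with the ideal property}, J. Funct. Anal. \textbf{177} (2000).

\bibitem{RS} L. Robert and L. Santiago, \emph{Classification of homomorphisms from $C_0(0,1]$ to a C*-algebra}, arXiv preprint, May 2009.

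\bibitem{Ror02} M. R\o rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{Ror04} M. R\o rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing C*-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{SV} A. Seth and E. Vilalta, \emph{Continuous functions over a pure C*-algebra}, preprint.

\bibitem{Vil} J. Villadsen, \emph{Simple C*-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998).

\bibitem{Was} S. Wassermann, \emph{C*-algebras associated with groups with Kazhdan's property T}, Ann. of Math. \textbf{134} (1991).

\bibitem{Win} W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure C*-algebras}, Invent. Math. \textbf{187} (2012).

\end{thebibliography}
\end{document}
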